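\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Bipartite rounding with guaranteed exclusion, and makespan below two on unrelated machines of bounded spread}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a rounding algorithm for bipartite graphs that selects a basis of a matroid on the left-nodes and reroutes a fractional assignment so that selected nodes lose a fixed amount of load. It is a worst-case counterpart of dependent rounding with strong negative correlation.

We apply it to makespan minimization on unrelated machines, where the factor $2$ of Lenstra, Shmoys \& Tardos (1990) remains the best known. An instance has \emph{spread} $\kappa$ if the finite processing times of each job differ by a factor of at most $\kappa$. For every constant $\kappa$, we obtain a deterministic polynomial-time $(2-c_\kappa)$-approximation with $c_\kappa>0$, and the same bound on the integrality gap of the configuration LP. Restricted assignment is the case $\kappa=1$. Earlier work on that case implies nothing below $2$ once $\kappa\ge 12/11$, even for the integrality gap. Our constant $c_\kappa$ is extremely small.
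\end{abstract}

\section{Introduction}

Rounding algorithms for unrelated machines have to control which jobs end up together. For weighted completion time, independent rounding stops at ratio $3/2$. Bansal, Srinivasan \& Svensson \cite{bss} passed this barrier with \emph{strong negative correlation}, which makes certain pairs of jobs share a machine less often than independence would predict. Harris \cite{harris} developed the idea into a general bipartite rounding scheme with ratio $1.398$, and iterated rounding has since given $1.36$ \cite{li} and $1.3168$ \cite{tongxu}.

The older barrier in this area is the factor $2$ for makespan, and it has a similar cause. Suppose the relaxation gives a machine one job of size $1$ with a small probability $h$, and otherwise a full load of smaller jobs. Some machine must take the large job. If that machine also keeps its usual jobs, its load is $2$. Here it does not help to make the collision less likely, because a single collision determines the makespan. We need \emph{exclusion}: every machine that takes such a job must give up part of its usual load.

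This paper shows how to enforce exclusion whenever the processing times of each job vary by a bounded factor. We do not improve the ratio for completion time, and makespan with unbounded spread remains open.

\subsection{Definitions and results for the bipartite-rounding setting}

Consider a simple bipartite graph with left-nodes $M$, right-nodes $J$ and edges $E$. We are given a vector $x\in(0,1]^E$ with $\sum_i x_{ij}=1$ for every $j\in J$, and weights $u_j>0$. The set $E_i$ of edges at a left-node $i$ is linearly ordered, and its initial segments are called \emph{prefixes}. For $P\subseteq E$ put $z(P)=\sum_{ij\in P}u_jx_{ij}$, and define $z'$ in the same way for a second vector $x'$. For any vector $u$ and set $K$, we write $u(K)=\sum_{j\in K}u_j$.

We are also given sets $U_1\subseteq U\subseteq M$ and a matroid on $U$ with rank oracle $\rk$. In the application, a basis is a set of machines that can accommodate the large jobs.

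\begin{theorem}\label{thm:round}
Let $b>0$, $\theta\in(0,1]$ and $\eps=\theta^3/10^6$. Suppose $\pi\in(0,\eps]^U$ satisfies:
\begin{itemize}
\item[(H1)] $\rk(U\setminus S)\ge \rk(U)-\pi(S)$ for all $S\subseteq U$.
\item[(H2)] If $i\in U_1$ and $K$ is a set of neighbors of $i$ with $u(K)>z(E_i)-2b$, then $\sum_{j\in K}u_j(1-x_{ij})\ge b\pi_i/\eps$.
\end{itemize}
Then a deterministic algorithm, polynomial for fixed $\theta$, finds a basis $H$ and $x'\in[0,1]^E$ such that:
\begin{itemize}
\item[(A1)] $\sum_i x'_{ij}=1$ for every $j\in J$.
\item[(A2)] $z'(P)\le z(P)+4b$ for every prefix $P$ of every left-node.
\item[(A3)] $z'(P)\le z(P)+\theta b$ for every prefix $P$ of a node in $H$.
\item[(A4)] $z'(E_i)\le z(E_i)-b$ for every $i\in H\cap U_1$.
\end{itemize}
\end{theorem}

Condition (H1) holds when $\pi$ dominates a fractional basis. Condition (H2) says that no set of jobs making up nearly all of the load of $i$ is permanently tied to $i$. The prefix constraints are what allow different machines to measure a job differently. Unlike the scheme of \cite{harris}, the theorem does not preserve marginals.

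\subsection{Machine-scheduling on unrelated machines}

In the problem $R||C_{\max}$, job $j$ has size $p_{ij}\in(0,\infty]$ on machine $i$, and we assign the jobs so as to minimize the largest load. Lenstra, Shmoys \& Tardos \cite{lst} gave a $2$-approximation and showed that any ratio below $3/2$ is NP-hard. The upper bound has improved only to $2-1/m$ on $m$ machines \cite{sv}. Closing the gap is a standard open problem \cite{sw}; see \cite{sst} for a recent account. The configuration LP has integrality gap $2$ \cite{vw}.

Much of the progress concerns \emph{restricted assignment}, where $p_{ij}\in\{p_j,\infty\}$. Svensson \cite{svensson} showed that the gap is below $2$ in this case. Jansen \& Rohwedder \cite{jr} improved the bound to $11/6$ and nearly attained it in quasi-polynomial time. Polynomial-time ratios below $2$ have been published for two job sizes \cite{ckl,annamalai,blmrs} and for jobs with two eligible machines \cite{eks}.

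Write $p_j=\min_i p_{ij}$. The instance has \emph{spread} $\kappa$ if every finite $p_{ij}$ is at most $\kappa p_j$. Different jobs may have arbitrarily different sizes, favorite machines and eligible sets. The class includes related machines with eligibility constraints and speeds within a factor $\kappa$. Replacing each finite $p_{ij}$ by $p_j$ loses a factor $\kappa$, so the results above give a bound below $2$ only when $\kappa<12/11$.

\begin{theorem}\label{thm:main}
For every $\kappa\ge1$ there is a constant $c_\kappa\ge\exp(-O(\kappa^{18}))$ such that $R||C_{\max}$ with spread $\kappa$ has a deterministic polynomial-time $(2-c_\kappa)$-approximation algorithm.

On these instances the configuration LP has integrality gap at most $2-c_\kappa$.
\end{theorem}

By \cite{vw}, the gap tends to $2$ as $\kappa\to\infty$. So the gap on a family of instances can approach $2$ only if the spread is unbounded, and some dependence on $\kappa$ is necessary.

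There are three ideas in the proof.

First, we cut the longer jobs into pieces and route the pieces by an integral flow. If a machine rarely holds a very large job, then the pieces of such jobs must pass through a single \emph{slot}. Pieces of medium jobs carry much more mass than pieces of large jobs. A large piece that keeps a medium piece out of the slot therefore lowers the total mass on the machine.

Second, on the machines where this gives no saving, an arithmetic argument shows that the LP must leave short jobs out of some configurations. This is hypothesis (H2).

Third, Theorem~\ref{thm:round} decides which of these machines may use their slots, and moves short jobs away from them.

Rounding large jobs only to a constant granularity goes back to Chakrabarty, Khanna \& Li \cite{ckl}. The local search behind Theorem~\ref{thm:round} descends from Haxell \cite{haxell} and Asadpour, Feige \& Saberi \cite{afs}. Its layers and its running-time analysis follow Annamalai, Kalaitzis \& Svensson \cite{aks}. Matroids were brought into this method by Davies, Rothvoss \& Zhang \cite{drz}, and polymatroids by Bamas et al.\ \cite{blmrs}, whose algorithm is the closest to ours. We need a version with demands on all prefixes, analyzed against (H1) and (H2). The arithmetic argument uses rounding functions like the dual feasible functions of Fekete \& Schepers \cite{fs}.

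\section{An overshoot inequality for random configurations}\label{sec:over}

We start with a fact about a single machine. If a random set of jobs has slightly more members above each threshold than a fixed set does, then its total size must sometimes exceed that of the fixed set by a definite amount. We write $y_+=\max\{y,0\}$, and $|X|$ for the measure of a set $X$ of reals.

\begin{lemma}\label{lem:over}
Let $1/\eta$ be a positive integer and $Q=(100/\eta)^{1+1/\eta}$. Let $C$ be a random finite multiset of positive reals with sum $L\le1$, and let $\ell(t)$ be the expected number of its members that exceed $t$. Let $s_1,\dots,s_d\in[\eta,1]$ with $d\le1/\eta$, and put $S=\sum_l s_l$ and $\bar k(t)=\#\{l:s_l>t\}$. Let $X\subseteq[\eta,1)$ with $|X|\le\eta/(10Q)$.

Then there is a real $q\ge100/\eta$ such that the grid $\mathcal G=\{1/q,2/q,\dots\}\cap(0,1)$ avoids $X$ and
\[
\bE\Bigl[\bigl(L-S-\tfrac1{4Q}\bigr)_+\Bigr]\ \ge\ \frac1{5q}\sum_{t\in\mathcal G}\bigl(\ell(t)-\bar k(t)\bigr).
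\]
\end{lemma}

\begin{proof}
Apply Dirichlet's simultaneous approximation theorem to the numbers $100s_l/\eta$. It gives an integer $q_0\in[100/\eta,Q]$ and integers $n_l$ with $|q_0s_l-n_l|\le\eta/100$. We take $q=q_0+\omega$ for a suitable $\omega\in[1/4,1/2]$.

For $n=1,\dots,q_0$, the maps $\omega\mapsto n/(q_0+\omega)$ have disjoint ranges. Their derivatives have magnitude at least $\eta/(2Q)$ wherever their values are at least $\eta$. So the values of $\omega$ for which $\mathcal G$ meets $X$ have measure at most $2Q|X|/\eta\le1/5$. Choose any other value.

A member $p$ of $C$ exceeds at most $qp$ grid points, for a total of at most $q_0L+1/2$. Since $qs_l\ge n_l-\eta/100+\eta/4>n_l$, we also have $\sum_{t\in\mathcal G}\bar k(t)\ge\sum_l n_l\ge q_0S-1/100$. Hence the integer
\[
Y=\sum_{t\in\mathcal G}\bigl(\#\{p\in C:p>t\}-\bar k(t)\bigr)
\]
satisfies $Y\le q_0(L-S)+0.51$. If $Y\ge1$, then $q_0(L-S)-1/4\ge Y-0.76\ge Y/5$. So in every case $(L-S-\frac1{4Q})_+\ge Y/(5q)$. Now take expectations.
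\end{proof}

\section{Bipartite rounding algorithm}\label{sec:round}

This section proves Theorem~\ref{thm:round}. Scale the weights so that $b=1$. Taking $K=\emptyset$ in (H2) shows that $z(E_i)\ge2$ for $i\in U_1$.

A \emph{cut} is a set $Z\subseteq E$ that meets every $E_i$ in a prefix, possibly empty. Cuts are closed under union and intersection. A cut \emph{touches} $i$ if $Z\cap E_i\neq\emptyset$, and it \emph{fills} $i$ if it touches $i$ and contains $E_i$. Let $M(Z)$ be the set of touched left-nodes, and let $J(Z)$ be the set of right-nodes all of whose edges lie in $Z$. Define
\[
w(Z)=z(Z)-u(J(Z))=\sum_{ij\in Z,\ j\notin J(Z)}u_jx_{ij}\ \ge 0,\qquad g(Z)=w(Z)+4|M(Z)|.
\]
For $i\in U$ define the \emph{demand}
\[
d_i(Z)=\begin{cases}0&\text{if $Z$ does not touch $i$,}\\ 5&\text{if $Z$ fills $i$ and $i\in U_1$,}\\ 4-\theta&\text{otherwise.}\end{cases}
\]
The \emph{strong demand} $d_i^+(Z)$ is larger by $\theta/2$ when $Z$ touches $i$, and is zero otherwise. Write $d_A=\sum_{i\in A}d_i$ and $d_A^+=\sum_{i\in A}d^+_i$.

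On the lattice of cuts, $g$ is submodular. The demands and $|M(Z)|$ are modular and nondecreasing. All minimizations below can therefore be done in polynomial time \cite{schrijver}.

\begin{proposition}\label{prop:flow}
If $g(Z)\ge d_H(Z)$ for all cuts $Z$, then we can find $x'$ satisfying (A1)--(A4).
\end{proposition}

\begin{proof}
Build a network in which the source supplies $u_j$ to each $j$. Each edge $ij$ becomes a node, fed by $j$ through an arc of infinite capacity. The nodes of $E_i$ form a path, in their given order, that ends at the sink. The arc leaving the last node of a prefix $P$ has capacity $z(P)+4-d_H(P)\ge0$. These capacities express (A2)--(A4).

Consider a source--sink cut of finite capacity. For each $i$, take the prefix that ends at the last node of $E_i$ on the source side, and let $Z$ be the union of these prefixes. Every right-node on the source side lies in $J(Z)$. So the capacity is at least $u(J)+g(Z)-d_H(Z)\ge u(J)$, and a maximum flow gives $x'$.
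\end{proof}

Call $H$ \emph{feasible} if it satisfies the hypothesis of Proposition~\ref{prop:flow}. The empty set is feasible. It suffices to show how to increase the size of a feasible independent set $H$ that is not a basis.

The procedure keeps cuts $\emptyset=T_0\subseteq T_1\subseteq\dots\subseteq T_l$ and sets $A_1,\dots,A_l\subseteq U\setminus H$ of waiting nodes. The pair $(T_t,A_t)$ is \emph{layer} $t$. Put
\[
g_t=g-\sum_{s\le t}d_{A_s},\qquad H_t=H\setminus M(T_t),\qquad \xi=\theta/64.
\]
Let $N_t$ be one plus the number of nodes of $H$ touched by $T_t$, plus the number filled by $T_t$. The \emph{height} of layer $t$ is $\lambda_t=\lfloor\log_{1+\xi}N_t\rfloor$. Starting from $l=0$, we repeat the following steps.

\begin{enumerate}
\item \textbf{Build.} Greedily choose a maximal set $A\subseteq U\setminus(H\cup M(T_l))$ such that $H_l\cup A$ is independent and
\begin{equation}\label{eq:strong}
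g_l(Z)-g_l(T_l)\ge d_A^+(Z)\qquad\text{for all cuts }Z\supseteq T_l.
\end{equation}
Increase $l$ by one, and set $A_l=A$ and $T_l=E$.

\item \textbf{Shrink.} Replace $T_l$ by a minimizer of $g_l(Z)-d_H(Z)$ over cuts with $T_{l-1}\subseteq Z\subseteq T_l$. If $T_l$ touches every node of $A_l$, go to Step 4.

\item \textbf{Exchange.} Remove from $A_l$, one at a time, each node $i$ not touched by $T_l$. If $i$ is not spanned by $H_{l-1}$, add it to $H$. If $H$ is then independent, stop. If $H$ has become dependent, its circuit meets $M(T_{l-1})$; delete from $H$ a node of the circuit that is touched by $T_s$, with $s$ as small as possible. When all these nodes have been handled, return to Step 2.

\item \textbf{Check.} Record $\lambda_l$. If some $\lambda_s$ with $s<l$ is below its recorded value, take the least such $s$, discard the later layers, set $l=s$, and go to Step 2. Otherwise go to Step 1.
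\end{enumerate}

\begin{proposition}\label{prop:inv}
At all times, $T_t$ minimizes $\psi_t=g_t-d_H$ among cuts containing $T_t$, for $0\le t\le l$. In particular, $H$ remains feasible.
\end{proposition}

\begin{proof}
The claim holds initially, and trivially for a new layer. Suppose Step 2 replaces $T$ by $T'$. For $Z\supseteq T'$, submodularity gives
\[
\psi_l(Z)\ge\psi_l(Z\cap T)+\psi_l(Z\cup T)-\psi_l(T)\ge\psi_l(T').
\]
Deleting a node from $H$ or from $A_l$ adds a nondecreasing function to $\psi_t$ or leaves it unchanged. This preserves the claim.

Finally, suppose a node not touched by $T_l$ moves from $A_l$ to $H$. Then $\psi_l$ is unchanged. For $t<l$, the difference $\psi_t-\psi_l$ is nondecreasing, so $\psi_t(Z\cup T_l)\ge\psi_t(T_l)$. Hence, for $Z\supseteq T_t$, we have $\psi_t(Z)\ge\psi_t(Z\cap T_l)\ge\psi_t(T_t)$. The last step holds because the move does not change $\psi_t$ on subsets of $T_l$.
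\end{proof}

It follows that $A=\emptyset$ satisfies \eqref{eq:strong}, so Step 1 is well defined.

Consider a moment when the procedure passes from Step 2 to Step 4 at layer $t$. The cut $T_t$ touches all of $A_t$, while $T_{t-1}$ touches none of it. By \eqref{eq:strong} and the choice of $T_t$,
\begin{equation}\label{eq:tight}
\tfrac\theta2|A_t|\ \le\ g_t(T_t)-g_{t-1}(T_{t-1})\ \le\ d_H(T_t)-d_H(T_{t-1})\ \le\ 4(N_t-N_{t-1}).
\end{equation}

The next two lemmas are proved together, by induction on the number of executions of Step 1.

\begin{lemma}\label{lem:grow}
Suppose that every set chosen so far in Step 1 had size at least $N_l/4$, for the values of $l$ and $N_l$ at that time. Then, on reaching Step 1 again, we have $0=\lambda_0<\lambda_1<\dots<\lambda_l$, and
\[
0\le g_l(T_l)\le512N_l/\theta,\qquad \sum_{t\le l}|A_t|\le1024N_l/\theta^2.
\]
\end{lemma}

\begin{proof}
Fix a layer $t$ and follow the rank of $A_t$ in the matroid contracted by $H_{t-1}$. Initially this rank is at least $N^0/4$, where $N^0$ is the value of $N_{t-1}$ when the layer is built.

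Dropping a node spanned by $H_{t-1}$ does not change the rank. Now consider an exchange. If the deleted node is not touched by $T_{t-1}$, then no node of the circuit is, so the span of $H_{t-1}$ is unchanged. Otherwise the rank falls by at most one and $N_{t-1}$ falls by at least one.

Layer $t$ survives Step 4 only while $\lambda_{t-1}$ is unchanged, and then $N^0\le(1+\xi)N_{t-1}$. So
\[
|A_t|\ge N^0/4-(N^0-N_{t-1})\ge N_{t-1}/8.
\]
By \eqref{eq:tight}, $N_t\ge(1+\xi)N_{t-1}$ when $\lambda_t$ is last recorded. Thus $\lambda_t>\lambda_{t-1}$.

At that moment we also have $N_t<(1+\xi)^{\lambda_t+1}$, and $T_t$ and $A_t$ have not changed since. As the heights are distinct, $\sum_t(1+\xi)^{\lambda_t+1}\le2N_l/\xi=128N_l/\theta$. Summing \eqref{eq:tight} over the layers gives the remaining bounds.
\end{proof}

\begin{lemma}\label{lem:build}
If the bounds of Lemma~\ref{lem:grow} hold on reaching Step 1, then the chosen set has $|A|\ge N_l/4$.
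\end{lemma}

\begin{proof}
Write $T=T_l$ and $\Psi=g_l-d^+_A$, and let $B=|A|+\sum_t|A_t|$. The function $\Psi$ is submodular and satisfies $\Psi\ge g-6B$. By \eqref{eq:strong}, $\Psi(Z)\ge\Psi(T)$ for $Z\supseteq T$. Put
\[
Y=\Psi(T)+6B\le6|A|+7000N_l/\theta^2.
\]
Let $S$ be the set of nodes of $U$ not spanned by $H_l\cup A$. Our aim is to bound $\pi(S)$.

Let $Z^*\supseteq T$ minimize $\Psi(Z)-3|M(Z)|$. Comparing with $T$ and using $\Psi(Z^*)\ge4|M(Z^*)|-6B$ gives
\[
|M(Z^*)|\le Y,\qquad \Psi(Z^*)\le\Psi(T)+3Y.
\]
Also $\Psi(Z)\ge\Psi(Z^*)$ whenever $Z\supseteq Z^*$.

Take $i\in S\setminus M(Z^*)$. Since $A$ is maximal, some cut $Z\supseteq T$ has $\Psi(Z)-\Psi(T)<d_i^+(Z)$, and this cut must touch $i$. Put $Z_i=Z\cup Z^*$. By submodularity,
\begin{equation}\label{eq:Zi}
\Psi(Z_i)-\Psi(Z^*)\le\Psi(Z)-\Psi(Z\cap Z^*)<d_i^+(Z_i)<6.
\end{equation}
The left side is at least $3|M(Z_i)\setminus M(Z^*)|$. So $i$ is the only node touched by $Z_i$ and not by $Z^*$.

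For each node of $M(Z^*)$, select a cut $Z_i$ whose prefix at that node is longest. Let $W$ be the union of $Z^*$ and the selected cuts. There are at most $Y$ selected cuts. By submodularity and \eqref{eq:Zi}, adding each one raises $\Psi$ by less than $6$. Therefore
\[
g(W)\le\Psi(W)+6B\le\Psi(T)+9Y+6B=10Y.
\]

Now take $i\in S\setminus M(W)$ and let $P=Z_i\cap E_i$. By construction, $Z^*\subseteq Z_i\setminus P\subseteq W$. Submodularity and \eqref{eq:Zi} give
\[
\Psi(W\cup P)-\Psi(W)\le\Psi(Z_i)-\Psi(Z_i\setminus P)<d_i^+(P).
\]
The left side equals $4+z(P)-u(K_i)$, where $K_i=J(W\cup P)\setminus J(W)$. There are two cases.
\begin{itemize}
\item If $P=E_i$ and $i\in U_1$, then $u(K_i)>z(E_i)-2$, and (H2) applies.
\item Otherwise $u(K_i)-z(P)>\theta/2$, and so $\sum_{j\in K_i}u_j(1-x_{ij})>\theta/2$.
\end{itemize}
In both cases $\sum_{j\in K_i}u_j(1-x_{ij})\ge\theta\pi_i/(2\eps)$.

The sets $K_i$ are disjoint. Each $j\in K_i$ has all of its other edges in $W$, so it contributes $u_j(1-x_{ij})$ to $w(W)$. Hence
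\[
\pi(S)\le\eps|M(W)|+2\eps\,w(W)/\theta\le2\eps\,g(W)/\theta\le20\eps Y/\theta.
\]

Let $\nu=|H\cap M(T)|+1$, so that $N_l\le2\nu$. By (H1), $|H|+1\le\rk(U)\le|H_l|+|A|+\pi(S)$. Therefore
\[
\nu\le|A|+\frac{20\eps}{\theta}\Bigl(6|A|+\frac{14000\,\nu}{\theta^2}\Bigr)\le1.01|A|+0.28\,\nu,
\]
and $|A|\ge\nu/2\ge N_l/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
While a layer exists, its number $N_t$ never increases. Between consecutive executions of Step 1, either a layer is appended with all earlier heights unchanged, or some height drops with all earlier heights unchanged. So the list $(\lambda_1,\dots,\lambda_l,\infty)$ decreases lexicographically.

By Lemmas~\ref{lem:grow} and~\ref{lem:build}, the heights are strictly increasing integers of size $O(\theta^{-1}\log|M|)$. There are only $|M|^{O(1/\theta)}$ such lists. The work between executions of Step 1 is polynomial, since Step 3 removes waiting nodes and Step 4 removes layers. So the procedure stops after polynomial time with a larger feasible independent set. Repeat it until $H$ is a basis, and apply Proposition~\ref{prop:flow}.
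\end{proof}

\section{Scheduling to minimize makespan}\label{sec:sched}

The algorithm has four steps.
\begin{itemize}
\item Solve the configuration LP, obtaining marginals $x_{ij}$.
\item Build a flow network for the longer jobs. It defines a matroid on a set $U$ of machines.
\item Apply Theorem~\ref{thm:round} to the short jobs, and route the longer jobs using the basis that it returns. This gives a new fractional assignment $x'$.
\item Round $x'$ by the method of Shmoys \& Tardos.
\end{itemize}

\subsection{The relaxation and the last step}

A solution of the configuration LP with target $T$ gives each machine $i$ a distribution over job sets $C$ with $\sum_{j\in C}p_{ij}\le T$. The marginals $x_{ij}=\Pr[j\in C]$ must satisfy $\sum_i x_{ij}=1$. For any fixed $\eps'>0$, we can in polynomial time either show that target $T$ is infeasible or find a solution with target $(1+\eps')T$ \cite{bs}. From now on we are given a solution, scaled to have target $1$. We keep only the edges $ij$ with $x_{ij}>0$.

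The \emph{profile} of machine $i$ is the function $m(t)=\sum_{j:p_{ij}>t}x_{ij}$. We refer to $t$ as a \emph{level}. Then $\vol=\int_0^1m(t)\,dt\le1$, and $m(t)\le1$ for $t\ge1/2$. Primes denote the corresponding quantities for $x'$.

\begin{lemma}[\cite{st}]\label{lem:st}
Any fractional assignment $x'$ can be rounded in polynomial time so that each machine has load at most $\int_0^1\lceil m'(t)\rceil\,dt$.
\end{lemma}

\begin{proof}
Require each machine to receive at most $\lceil m'(t)\rceil$ jobs of size greater than $t$, for every $t\ge0$. These constraints are nested and have integer bounds, and $x'$ satisfies them. So they have an integral solution, by integrality of flows.
\end{proof}

\subsection{Parameters and job classes}

We may assume that $\kappa$ is an integer. Define, in this order,
\begin{gather*}
\beta=12\kappa^2,\qquad \theta=1/\beta,\qquad \eps=\theta^3/10^6,\qquad R=10\kappa\beta/\eps,\qquad \eta=\frac{\eps}{200\kappa^2R},\qquad a=8\kappa\eta,\\
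Q=(100/\eta)^{1+1/\eta},\qquad \gamma=\frac{\eta}{40Q},\qquad \zeta=\frac{\gamma\eta}{100R},\qquad b=\beta\eta\zeta,\qquad \Delta=3R\zeta,\qquad \delta=\eta\zeta.
\end{gather*}
Appendix~\ref{app} collects the inequalities (P1)--(P5) among these numbers that we use. We will obtain makespan at most $2-\delta$.

A job is \emph{short} if $p_j\le2\eta$, \emph{medium} if $2\eta<p_j\le a$, and \emph{large} if $p_j>a$. Medium and large jobs together are \emph{long}. On any machine, short jobs have size at most $2\kappa\eta$ and medium jobs have size at most $\kappa a$. Note that the size ranges of the classes overlap.

An edge $ij$ is \emph{huge} if $p_{ij}>3/4$; its job is then large. On a given machine we write $m=\ell+n$, where $\ell$ is the profile of the long jobs and $n$ is the profile of the short jobs. We put $h=m(3/4)$.

Theorem~\ref{thm:round} will be applied to the short jobs, with weights $u_j=\min\{\kappa p_j,\eta\}$. Each $E_i$ is ordered by decreasing value of $r_{ij}=p_{ij}/u_j$. Note that $1/\kappa\le r_{ij}\le2\kappa$.

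\begin{observation}\label{obs:short}
The output of Theorem~\ref{thm:round} has the following properties.
\begin{itemize}
\item[(a)] For $t\ge\eta$ we have $n'(t)\le n(t)+4\beta\zeta$. On a machine of $H$ we have $n'(t)\le n(t)+\zeta$.
\item[(b)] We have $\int_0^\eta(n'-n)\le4b$. On a machine of $H\cap U_1$ we have $\int_0^\eta(n'-n)\le\eta\zeta-12\kappa\eta\zeta$.
\end{itemize}
\end{observation}

\begin{proof}
Let $P_s$ be the prefix $\{ij:r_{ij}>s\}$. A short job has $p_{ij}>\eta$ exactly when $r_{ij}>1$, and in that case $u_j=\eta$. So $n(t)=z(P_{t/\eta})/\eta$ for $t\ge\eta$, and (a) follows from (A2) and (A3).

Also $\min\{p_{ij},\eta\}=u_j\min\{r_{ij},1\}$, so $\int_0^\eta n=\int_0^1z(P_s)\,ds$. Since $P_s=E_i$ for $s<1/\kappa$, properties (A2)--(A4) give the bounds $4b$ and $\theta b-b/\kappa$.
\end{proof}

\subsection{Pieces and slots}

Cut each large job into pieces of mass $\zeta$, and each medium job into pieces of mass $R\zeta$. The vector $x$ is then a fractional flow of pieces from jobs to machines.

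On each machine, the long edges are divided into groups, each containing jobs of a single class. A group is sorted by decreasing size and forms a path. The arc following an edge has capacity equal to the LP flow through it, rounded up to an integer. Thus, in any feasible flow, the mass of a group above any level exceeds its LP value by less than one piece.

If $h=0$ or $h>\eps\zeta$, there are two groups, large and medium, and both paths lead to the sink.

The other machines are called \emph{light}. On a light machine put $y=h/\zeta\in(0,\eps]$. For $t\in[0,3/4)$, let $F(t)$ and $G(t)$ be the fractional numbers of large and of medium pieces whose jobs have size greater than $t$. Define
\[
I(t)=\lceil G(t)+y\rceil-1,\qquad f(t)=G(t)+y-I(t)\in(0,1],\qquad v(t)=\zeta F(t)+R\zeta I(t).
\]
These definitions give the identity
\begin{equation}\label{eq:id}
\ell(t)+Rh=v(t)+R\zeta f(t).
\end{equation}

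A light machine receives a \emph{slot at level $t$}, for a value $t\in[\eta,3/4)$ chosen below. The slot is an arc of capacity one into the sink. There are five groups:
\begin{itemize}
\item The huge edges. Their path leads only to the slot.
\item The medium edges of size greater than $t$. Their path leads to the slot, and also to the sink by an arc of capacity $I(t)$.
\item The non-huge large edges of size greater than $t$. Their path leads to the slot, and also to the sink by an arc of capacity $F_1$.
\item The remaining medium edges and the remaining large edges. These two paths lead to the sink.
\end{itemize}
For a \emph{loose} slot we take $F_1=\lceil F(t)-y\rceil$. For a \emph{tight} slot we take $F_1=\lceil F(t)+(f(t)-y)_+\rceil-1$. Write $v^*(t)=\zeta\lceil F(t)+(f(t)-y)_+\rceil+R\zeta I(t)$.

\begin{proposition}\label{prop:slot}
The LP flow is feasible, and it sends only $\max\{f(t),y\}$ through a loose slot. In any integral flow that puts a huge piece on the machine,
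\[
\ell'(t)\le v(t)+2\zeta\quad\text{for a loose slot,}\qquad\ell'(t)\le v^*(t)\quad\text{for a tight slot.}
\]
\end{proposition}

\begin{proof}
The huge pieces send $y$ to the slot, and the medium pieces send $(G-I)_+=(f-y)_+$. The total is $\max\{f,y\}\le1$. The other large pieces send $(F-y-F_1)_+$. This is zero for a loose slot, and at most $1-\max\{f,y\}$ for a tight slot.

A huge piece fills the slot. In that case the long mass above $t$ is at most $\zeta(F_1+1)+R\zeta I$.
\end{proof}

\subsection{Placing the slot of a light machine}\label{sec:cases}

Let $k(t)$ be the integer nearest to $m(t)$, chosen so that $e(t)=m(t)-k(t)\in(-1/2,1/2]$. Let $e_{\mathrm{tot}}=\int_\eta^1e(t)_+\,dt$. We define three sets of levels. At each of them, a slot can hold the profile down to $k(t)$.
\begin{align*}
X_1&=\{t\in[2\kappa\eta,3/4):\ v^*(t)\le k(t)\},\\
X_2&=\{t\in[\eta,2\kappa\eta):\ v(t)+n(t)+(4\beta+2)\zeta\le k(t)\},\\
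X_3&=\{t\in[\eta,2\kappa\eta):\ f(t)\le\eps\ \text{ and }\ e(t)+Rh+3\zeta\le0\}.
\end{align*}
Each set is a finite union of intervals that are closed on the left.

\medskip\noindent\textbf{Case 1: some $X_c$ has measure at least $\gamma$.} Since $m(\eta)\le1/\eta$, the function $k$ takes at most $2/\eta$ values on $X_c$. So it equals some integer $k^*$ on a subset $X^*\subseteq X_c$ of measure at least $\gamma\eta/2$. Place the slot at $t^*=\min X^*$. It is tight if $c=1$ and loose otherwise. If $c=3$, put the machine in $U\setminus U_1$.

\medskip\noindent\textbf{Case 2: all three sets have measure less than $\gamma$.} Place a loose slot at level $\eta$, and let
\[
\Gamma=(1-\vol)+e_{\mathrm{tot}}/2+\eta R\zeta f(\eta).
\]
If $\Gamma<5b$, put the machine in $U_1$, and hence in $U$.

\medskip
No other machines belong to $U$. For $i\in U$, let $\pi_i$ be the LP flow through its slot. Then $0<\pi_i\le\eps$. In Case 1 this follows from the definition of $X_3$. In Case 2 it holds because $f(\eta)<5\beta/R\le\eps$.

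\begin{proposition}\label{prop:matroid}
There is a matroid on $U$, with a polynomial-time rank oracle, that satisfies (H1). For each of its bases $H$, some integral flow routes all pieces and uses no slot of $U\setminus H$.
\end{proposition}

\begin{proof}
Split the arcs into the sink into parallel unit arcs. The maximum flow that uses only a given subset of these arcs is the rank function of a matroid, namely a gammoid \cite{schrijver}. Contract all sink arcs other than the slots of $U$.

The LP flow routes every piece. Hence so does an integral flow that uses only the contracted arcs and a basis. Closing the slots of $S\subseteq U$ removes only $\pi(S)$ from the LP flow, which gives (H1).
\end{proof}

\section{Determining the approximation ratio}

Two things remain. We must verify (H2), so that Theorem~\ref{thm:round} applies, and we must bound the loads. Both parts use the following facts about levels at which a slot does not help.

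\begin{lemma}\label{lem:levels}
On a light machine, let $t\in[\eta,1)$ lie outside $X_1\cup X_2\cup X_3$.
\begin{itemize}
\item[(a)] If $t<2\kappa\eta$, then $e(t)\ge-Rh-3\zeta$.
\item[(b)] If $2\kappa\eta\le t<3/4$, then $v(t)+\zeta f(t)>k(t)$ and $e(t)\ge-Rh$.
\item[(c)] If $t\ge\kappa a$, then $e(t)\ge0$. If $1/2\le t<3/4$, then $e(t)\ge h$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:id}, $e+Rh=v+n-k+R\zeta f$.

(a) Suppose $e+Rh+3\zeta<0$. Since $t\notin X_3$, we have $f>\eps$. Then $v+n-k<-3\zeta-R\eps\zeta\le-(4\beta+2)\zeta$, which puts $t$ in $X_2$.

(b) Here $n=0$ and $v^*>k$. Since $k-R\zeta I$ is a multiple of $\zeta$, the ceiling in $v^*$ can be removed, giving $v+\zeta(f-y)_+>k$. Hence $v+\zeta f>k$ and $e+Rh>(R-1)\zeta f$.

(c) For $\kappa a\le t<3/4$ we have $G=I=0$, $f=y$ and $v=m$. So the inequality in the proof of (b) reads $m>k$. If also $t\ge1/2$, then $m\le1$ forces $k=0$, and so $e=m\ge h$. For $t\ge3/4$ we have $m\le h$ and $k=0$.
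\end{proof}

\subsection{Short jobs can leave the machines of $U_1$}

\begin{lemma}\label{lem:H2}
Every machine $i\in U_1$ satisfies (H2).
\end{lemma}

\begin{proof}
Let $K$ be a set of short neighbors of $i$ with $u(K)>z(E_i)-2b$, and put $\mu=\sum_{j\in K}u_j(1-x_{ij})$. If $\mu\ge b$ we are done, because $\pi_i\le\eps$. So assume $\mu<b$. Then
\begin{equation}\label{eq:rest}
\sum_{\text{short }j\notin K}u_jx_{ij}=z(E_i)-u(K)+\mu<3b.
\end{equation}
We will apply Lemma~\ref{lem:over} to the sizes of the long jobs in a random configuration of machine $i$.

\medskip\noindent\emph{The fixed set.}
Let $\bar k(t)$ be the integer nearest to $\ell(t)$, and let $\bar e=\ell-\bar k$. The functions $\ell,\bar k,v,f$ are constant on $[0,2\eta]$, and $\bar k(0)\le1/\eta$. So $\bar k$ is the counting function of at most $1/\eta$ numbers in $[\eta,1]$. Their sum is $S=\int_0^1\bar k$.

Let $X$ be the union of $X_1,X_2,X_3$ and the set $\{t\in[\eta,1):e(t)>1/4\}$. Since $e_{\mathrm{tot}}<10b$, the last set has measure at most $40b\le\gamma$. Thus $|X|\le4\gamma=\eta/(10Q)$.

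Let $n_K(t)=\#\{j\in K:p_{ij}>t\}$. For $t\ge\eta$, the short jobs of size greater than $t$ have $u_j=\eta$. So \eqref{eq:rest} and $\mu<b$ give
\begin{equation}\label{eq:nK}
-\beta\zeta\le n(t)-n_K(t)\le3\beta\zeta.
\end{equation}
For $t\in[\eta,1)\setminus X$ we have $|e|\le1/4$, by Lemma~\ref{lem:levels}. At these levels it follows that $k=\bar k+n_K$ and $\bar e=e-(n-n_K)$.

\medskip\noindent\emph{The set $K$ fills the remaining space.}
We have $\bar e\le e+\beta\zeta$ on $[\eta,1)\setminus X$, and $\bar e\le1/2$ on $X$. Also $\bar e$ takes the same value on $[0,\eta)$ as on $[\eta,2\eta)$. Hence
\[
\int_0^1\bar e\le2\int_\eta^1\bar e_+\le20b+2\beta\zeta+4\gamma.
\]
Write $p(K)=\sum_{j\in K}p_{ij}$. By \eqref{eq:rest} and $r_{ij}\le2\kappa$, we have $p(K)\ge\int_0^1n-6\kappa b$. Moreover, $\int_0^1n=\vol-S-\int_0^1\bar e$, and $\vol>1-5b$. By (P3),
\[
p(K)\ge1-S-5\gamma\ge1-S-\tfrac1{4Q}.
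\]
A configuration whose long jobs have total size $L$ must omit jobs of $K$ of total size at least $L+p(K)-1$. Taking expectations,
\begin{equation}\label{eq:miss}
2\kappa\mu\ \ge\ \sum_{j\in K}p_{ij}(1-x_{ij})\ \ge\ \bE\bigl[(L-S-\tfrac1{4Q})_+\bigr].
\end{equation}

\medskip\noindent\emph{Lower bounds on $\bar e$ outside $X$.}
For $t<a$, all large jobs have size greater than $t$, so $F(t)=F(0)$. Integers are multiples of $R\zeta$. Hence there is a single number $\phi\in[0,R\zeta)$ with
\[
v(t)-\bar k(t)\in-\phi+R\zeta\,\mathbb Z\qquad\text{for all }t<a.
\]
Put $\phi_0=\phi$ if $\phi\le9\beta\zeta$, and $\phi_0=0$ otherwise. Recall that $R\ge18\beta$.

Let $t\in[\eta,2\kappa\eta)\setminus X$. Since $t\notin X_2$, inequality \eqref{eq:nK} gives $v-\bar k>-9\beta\zeta$. Therefore $v-\bar k\ge-\phi_0$, and by \eqref{eq:id},
\begin{equation}\label{eq:low}
\bar e(t)+Rh\ge R\zeta f(t)-\phi_0.
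\end{equation}
The interval $[\eta,2\eta)$ is not contained in $X$, and both sides of \eqref{eq:low} are constant on $[0,2\eta]$. So \eqref{eq:low} also holds for all $t<2\eta$, with $f(t)=f(\eta)$.

For $t\ge2\kappa\eta$ we have $n=0$, so $\bar k=k$ and $\bar e=e$. We claim that
\begin{equation}\label{eq:mid}
\bar e(t)+Rh\ge\phi_0\qquad\text{for }t\in[2\kappa\eta,a)\setminus X.
\end{equation}
If $\phi_0=0$, this is Lemma~\ref{lem:levels}(b). Otherwise $\phi_0=\phi\le R\zeta/2$. The same lemma gives $v-k>-\zeta f\ge-\zeta$, which leaves two possibilities.
\begin{itemize}
\item If $v-k\ge R\zeta-\phi$, then $\bar e+Rh\ge R\zeta-\phi\ge\phi$.
\item If $v-k=-\phi$, then $\zeta f>\phi$, and so $\bar e+Rh=R\zeta f-\phi\ge\phi$.
\end{itemize}
This proves \eqref{eq:mid}. Levels $t\ge a$ are covered by Lemma~\ref{lem:levels}(b) and (c).

\medskip\noindent\emph{Summing over the grid.}
Take $q$ and $\mathcal G$ from Lemma~\ref{lem:over}. Since $q\ge100/\eta$, a subinterval of $(0,1)$ of length $s\ge\eta$ contains between $0.9sq$ and $1.1sq$ grid points. In particular $[2\kappa\eta,a)$, which has length $6\kappa\eta$, contains more grid points than $(0,2\kappa\eta)$ does. So the terms $\phi_0$ in \eqref{eq:mid} outweigh those in \eqref{eq:low}. Using (P2), we get
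\[
\frac1q\sum_{t\in\mathcal G}\bar e(t)\ \ge\ \frac{0.9h}4-1.1\kappa aRh+1.8\eta R\zeta f(\eta)\ \ge\ \frac h{10}+\eta R\zeta f(\eta).
\]
Combining this with Lemma~\ref{lem:over}, \eqref{eq:miss} and (P5),
\[
\mu\ \ge\ \frac{\zeta y}{100\kappa}+\frac{\eta R\zeta f(\eta)}{10\kappa}\ \ge\ \frac b\eps\bigl(y+f(\eta)\bigr)\ \ge\ \frac{b\pi_i}\eps.\qedhere
\]
\end{proof}

\subsection{The loads}

Theorem~\ref{thm:round} now gives a basis $H$ and an assignment of the short jobs. Proposition~\ref{prop:matroid} gives an integral flow of the pieces. Together these define $x'$. If a machine of $U$ receives a huge piece, then its slot is used, and so the machine lies in $H$.

Every machine has at most three groups of large edges and two groups of medium edges. With Observation~\ref{obs:short} and (P1), this gives
\begin{equation}\label{eq:pert}
\ell'(t)\le\ell(t)+\Delta\ \text{ for all }t,\qquad m'(t)\le m(t)+\Delta\ \text{ for }t\ge\eta,\qquad\int_0^\eta(n'-n)\le4b.
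\end{equation}

\begin{lemma}\label{lem:load}
Every machine satisfies $\int_0^1\lceil m'\rceil\le2-\delta$.
\end{lemma}

\begin{proof}
If the machine has no huge piece, then $m'$ vanishes from $3/4$ on. By \eqref{eq:pert}, the integral is at most $3/4+1+\Delta+4b\le2-\delta$. So assume that it has a huge piece.

\medskip\noindent\emph{The machine is not light.}
Then $h>\eps\zeta$. Only large jobs have size greater than $\kappa a$, and they form a single group. Since $1/\zeta$ is an integer, $\lceil m'\rceil\le\lceil m\rceil$ for $t\ge\kappa a$. On $[1/2,3/4)$ we have $\lceil m\rceil=1\le m+1-h$. For $t<\kappa a$ we use $\lceil m'\rceil\le m'+1$ and \eqref{eq:pert}. By (P4), the integral is at most
\[
2-h/4+\kappa a\Delta+4b\le2-\delta.
\]

\medskip\noindent\emph{The machine is light and in Case 1.}
We claim that $m'(t^*)\le k^*$. For $X_1$ and $X_2$, this follows from Proposition~\ref{prop:slot} and Observation~\ref{obs:short}(a). For $X_3$ the machine lies in $H$, so the same two facts and \eqref{eq:id} give
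\[
m'(t^*)\le v+n+3\zeta\le m+Rh+3\zeta\le k^*.
\]
Since $m'$ is nonincreasing, $\lceil m'\rceil\le k^*\le m+1/2$ throughout $X^*$. Elsewhere we use $\lceil m'\rceil\le m'+1$ and \eqref{eq:pert}. By (P3), the integral is at most $2+\Delta+4b-\gamma\eta/4\le2-\delta$.

\medskip\noindent\emph{The machine is light and in Case 2.}
For $t\ge\eta$, \eqref{eq:pert} gives $\lceil m'\rceil\le k+1=m+1-e$. When $e<-\Delta$ it gives the better bound $\lceil m'\rceil\le k\le m+1$. Therefore
\[
\int_\eta^1\lceil m'\rceil\le\int_\eta^1(m+1)-e_{\mathrm{tot}}+\int_{\{t\ge\eta\,:\,-\Delta\le e(t)<0\}}|e|.
\]
The levels of $X_1\cup X_2\cup X_3$ contribute at most $3\gamma\Delta\le\eta\zeta$ to the last integral. By Lemma~\ref{lem:levels}, the other levels contribute at most $\kappa aRh+6\kappa\eta\zeta$.

For $t<\eta$ we use $\lceil m'\rceil\le\ell'(\eta)+n'(t)+1$. By Proposition~\ref{prop:slot} and \eqref{eq:id},
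\[
\ell'(\eta)\le\ell(\eta)+Rh-R\zeta f(\eta)+2\zeta.
\]
Lemma~\ref{lem:levels}(c) gives $e_{\mathrm{tot}}\ge(1/4-\gamma)h\ge h/5$. By (P2), it follows that $(\kappa a+\eta)Rh\le h/10\le e_{\mathrm{tot}}/2$. Adding the two ranges of levels,
\[
\int_0^1\lceil m'\rceil\ \le\ 2-\Gamma+9\kappa\eta\zeta+\int_0^\eta(n'-n).
\]
If $\Gamma\ge5b$, the right side is at most $2-b+9\kappa\eta\zeta\le2-\delta$. If $\Gamma<5b$, the machine lies in $H\cap U_1$. Then Observation~\ref{obs:short}(b) bounds the right side by $2+\eta\zeta-3\kappa\eta\zeta\le2-\delta$.
\end{proof}

\subsection{Combining the steps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:st} and~\ref{lem:load}, any solution of the configuration LP with target $T$ can be rounded to makespan $(2-\delta)T$. This bounds the integrality gap.

For fixed $\kappa$, every step is deterministic and takes polynomial time. Lemma~\ref{lem:over} is used only in the analysis. Binary search on $T$, with the LP solved to accuracy $\delta/4$, gives ratio $(2-\delta)(1+\delta/4)\le2-\delta/2$. So we may take $c_\kappa=\delta/2$.

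Finally, $1/\eta=O(\kappa^{17})$, and hence $\log(1/\delta)=O(\log Q)=O(\kappa^{18})$.
\end{proof}

\appendix
\section{Relations among the parameters}\label{app}

\begin{itemize}
\item[(P1)] The numbers $R$, $1/\eta$ and $1/(R\zeta)=4000Q/\eta^2$ are integers. We have $R\eps=10\kappa\beta\ge5\beta$ and $R\ge18\beta$. In particular, $3\zeta+2R\zeta+4\beta\zeta\le\Delta$.

\item[(P2)] We have $\kappa aR=\eps/25\le1/20$. So $\kappa a<1/2$, and the job of a huge edge has $p_j>3/(4\kappa)>a$.

\item[(P3)] We have $R\zeta=\gamma\eta/100$, and each of $\kappa b$, $\beta\zeta$, $\delta$ and $Rh$ (on a light machine) is at most $R\zeta$. Therefore
\[
\Delta+4b+\delta\le\gamma\eta/4,\qquad 40b\le\gamma,\qquad 31\kappa b+2\beta\zeta\le\gamma,\qquad 5\gamma\le\frac1{4Q}.
\]
Since $Q\ge R$, we also have $3\gamma\Delta\le\eta\zeta$.

\item[(P4)] We have $\kappa a\Delta=0.12\,\eps\zeta$, and $4b+\delta\le5\beta\eta\zeta\le\eps\zeta/40$.

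\item[(P5)] We have $\eta\le\eps/(100\kappa\beta)$, so $\zeta/(100\kappa)\ge b/\eps$. By the definition of $R$, also $\eta R\zeta/(10\kappa)=b/\eps$.
\end{itemize}

\end{document}
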